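# Polynomial mixing for the critical planar random-cluster model and the four-state Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the critical random-cluster model on the square lattice mixes in polynomial time for every real $q\in[1,4]$, with periodic, free or wired boundary conditions. We prove the same for the critical four-state Potts model with periodic or free boundary conditions. For non-integer $q$, and for $q=4$, the best previous bound was $n^{O(\log n)}$. Both results follow from a criterion valid in every dimension, whose only hypothesis is a bound on annulus crossings. The proof adapts the argument of Cancrini, Martinelli, Roberto and Toninelli for a critical kinetically constrained model on trees.

## 1. Introduction

Let $G=(V,E)$ be a finite graph, $p\in(0,1)$ and $q\ge1$. The random-cluster (FK) measure on sets $\omega\subset E$ of open edges is
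$$\phi_G(\omega)\propto p^{|\omega|}(1-p)^{|E|-|\omega|}q^{k(\omega)},$$
where $k(\omega)$ is the number of clusters of $(V,\omega)$. For integer $q\ge2$, the Potts measure on $\{1,\dots,q\}^V$ is proportional to $\exp(\beta\sum_{xy\in E}\mathbf 1\{\sigma_x=\sigma_y\})$. We always set $p=1-e^{-\beta}$. These definitions correspond to free boundary conditions. The wired FK measure on a box is obtained by identifying all boundary vertices.

Glauber dynamics resamples each edge (FK) or each spin (Potts) at rate one from its conditional law. Its relaxation time $t_{\rm rel}$ is the best constant in
$$\operatorname{Var}f\le t_{\rm rel}\,\mathcal E(f),\qquad \mathcal E(f)=\sum_i\mathbb E\big[\operatorname{Var}(f\mid\text{all coordinates except }i)\big].$$
The worst-case total variation mixing time satisfies $t_{\rm mix}\le t_{\rm rel}\log(4/\pi_{\min})$, where $\pi_{\min}$ is the smallest stationary probability.

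### Previous results

On $\mathbb Z^2$ the critical point is $p_c=\sqrt q/(1+\sqrt q)$ [BD12]. Blanca and Sinclair [BS17] proved optimal mixing of the FK dynamics on an $n\times n$ box for each fixed $p\ne p_c$. They left open the critical case, where the mixing time was predicted to be polynomial for $q\le4$ and exponential for $q>4$. The following is known at $p_c$.

- For $q=2$, Lubetzky and Sly [LS12] proved polynomial mixing of the spin dynamics. Guo and Jerrum [GJ18] proved it for the $q=2$ FK dynamics on all graphs.
- Gheissari and Lubetzky [GL18] proved, for both dynamics on the torus, a polynomial bound for $q=3$ and the bound $n^{O(\log n)}$ for $q=4$. Together with [DGHMT21], their work gives an exponential lower bound for all $q>4$.
- For all real $q\in(1,4]$, Gheissari and Lubetzky [GL20] proved the bound $n^{O(\log n)}$ for the FK dynamics.

To my knowledge, these quasi-polynomial bounds have not been improved.

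### Results

**Theorem 1.** *Let $q\in[1,4]$. There are $C,z<\infty$, depending only on $q$, such that the following hold for all $n\ge3$.*

*(a) At $p=p_c$, the FK dynamics has $t_{\rm mix}\le Cn^z$ on the torus $(\mathbb Z/n\mathbb Z)^2$, on the wired $n\times n$ box, and on every subgraph of that box with free boundary conditions.*

*(b) For $q\in\{2,3,4\}$ and $p=p_c$, the Potts dynamics has $t_{\rm mix}\le Cn^z$ on the torus and on every subgraph of the box with free boundary conditions.*

*(c) On the torus, $t_{\rm rel}\le C\min\{n,|p-p_c|^{-1}\}^z$. This holds for the FK dynamics at every $p\in(0,1)$, and for the Potts dynamics at every $p\le p_c$.*

The new cases are the non-integer values of $q$, and $q=4$ for both dynamics. Combined with the lower bound above, Theorem 1 completes the predicted dichotomy: **the critical FK and Potts dynamics on the two-dimensional torus mix in polynomial time if and only if $q\le4$.** By Ullrich's comparison [U14], the critical $q=4$ Swendsen–Wang dynamics on the torus also mixes in polynomial time.

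Theorem 1 follows from a general criterion. Let $\Lambda_s=[-s,s]^d\cap\mathbb Z^d$, and let $\phi^{\rm w}_{s,p}$ be the wired FK measure on $\Lambda_s$.

**Theorem 2.** *Let $d\ge2$, $q\ge1$ and $p_0,\kappa\in(0,1)$. Assume that*
$$\phi^{\rm w}_{2s,p_0}(\Lambda_s\leftrightarrow\partial\Lambda_{2s})\le1-\kappa\qquad\text{for all integers }s\ge1.\tag{H}$$
*Then there are $C,z<\infty$, depending only on $d,q,p_0,\kappa$, with the following property. For all $n\ge3$, all $p\le p_0$ and every subgraph $G$ of $(\mathbb Z/n\mathbb Z)^d$, the FK dynamics on $G$ satisfies*
$$t_{\rm rel}\le C\min\{n,(p_0-p)^{-1}\}^z .$$
*For integer $q\ge2$, so does the Potts dynamics.*

The exponent we obtain is far from optimal. We also do not treat general boundary conditions, for which [GL18, GL20] give quasi-polynomial bounds in further cases.

### The method

The usual recursion bounds the relaxation time of a box by that of smaller boxes under the boundary conditions induced on them. Two obstacles make it lose a power of $n$ at each scale. FK boundary conditions contain long-range connections, and at $q=4$ the crossing estimates are not expected to hold up to the boundary.

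We follow instead the scheme of [CMRT15, Section 2.1]. There one inserts an auxiliary percolation constraint into a sum of conditional variances. The part where the constraint fails is bounded by the failure probability times variances of the same kind, and is absorbed. What remains is a recursion over geometric scales that loses only a constant per scale.

Here we apply this scheme to $S(\ell)$, the sum of the expected conditional variances over all boxes of radius $\ell$. We prove
$$S(2\ell)\le a\,S(\ell)+\frac1{4a}\,S(4\ell)$$
for a constant $a$, and absorb the last term by induction downwards from the largest scale. The small boxes are allowed to protrude from the large one. Resampling them can therefore create a free boundary exactly where the large box has to be cut, and only bulk crossing estimates are needed.

We also use coupling beyond a closed cutset, as in [LS12], and a cost of $q$ per long-range connection, as in [GL20]. We use a constrained two-block inequality in the style of [CMRT08], and a superexponential bound on the number of crossing clusters in the spirit of [A97]. Lemma 7 is related in spirit to the subcritical "shattering–escape" dichotomy of [BGPZ26].

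## 2. Setting

In Sections 2–6 we assume (H) and $p\le p_0$. Constants $C,c>0$ depend only on $d,q,p_0,\kappa$, unless other parameters are shown.

Let $T=(\mathbb Z/n\mathbb Z)^d$, with the $\ell^\infty$ distance $\rho$. By adding isolated vertices we may assume that $G$ has vertex set $T$. For $A\subset T$ and an integer $r\ge0$, put
$$A^r=\{x:\rho(x,A)\le r\},\qquad \emptyset^r=\emptyset,\qquad\Lambda_r(x)=\{x\}^r .$$
An edge *meets* $A$ if it has an endpoint in $A$. The symbol $\leftrightarrow$ refers to paths of open edges, never to connections through a wiring.

We treat the two dynamics together.

- In the **FK case**, $\mathbb P=\phi_G$ and $f$ is a function of $\omega$.
- In the **Potts case**, $f$ is a function of $\sigma$, and $\mathbb P$ is the Edwards–Sokal measure
$$\mathbb P(\sigma,\omega)\propto\prod_{xy\in E}\big[(1-p)\mathbf 1\{\omega_{xy}=0\}+p\,\mathbf 1\{\omega_{xy}=1,\ \sigma_x=\sigma_y\}\big].$$
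Its marginals are the Potts and FK measures.

The *block* $[A]$ consists of the variables $\omega_e$ with $e$ meeting $A$ and, in the Potts case, the spins in $A$. Let $\mathcal F_A$ be generated by the variables **outside** $[A]$. We fix $f$ and write
$$\mathbb E_Af=\mathbb E[f\mid\mathcal F_A],\qquad \operatorname{Var}_Af=\operatorname{Var}(f\mid\mathcal F_A),\qquad D(A)=\mathbb E[\operatorname{Var}_Af].$$
For every event $\mathcal B\in\mathcal F_A$,
$$\mathbb E[\mathbf 1_{\mathcal B}\operatorname{Var}_Af]=\min\big\{\mathbb E[\mathbf 1_{\mathcal B}(f-g)^2]:\ g\text{ is }\mathcal F_A\text{-measurable}\big\}.\tag{1}$$
In particular $D$ is increasing in $A$, with $D(\emptyset)=0$ and $D(T)=\operatorname{Var}f$.

Let $\psi_U$ be the FK measure on the edges of $G$ that meet $U$, with all vertices of $T\setminus U$ identified. We use the FKG inequality and the standard monotonicity of FK measures in $p$, in the edge set and in the boundary condition [G06, Chapters 3–4]. We record three facts.

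**(F1) Closed boundaries decouple.** Fix the variables in $[I]$ so that all edges between $I$ and $T\setminus I$ are closed. Then the other variables follow the same model on $G$ with $I$ removed. This holds because the weights factorize.

**(F2) Domination.** Condition $\mathbb P$ on $\mathcal F_U$ and on the states of a set $F$ of edges meeting $U$. The remaining edges meeting $U$ are then stochastically dominated by $\psi_U$, conditioned on any states on $F$ that are pointwise at least as large.

In the FK case, (F2) is monotonicity in boundary conditions. In the Potts case, the edge law given $\mathcal F_U$ is $\psi_U$ conditioned on the event that no two vertices of $T\setminus U$ with different spins are joined. This event is decreasing. By FKG for $\psi_U(\,\cdot\mid\omega_F)$, conditioning on it can only lower the law.

**(F3) Local bounds.** Put $\alpha(s)=\phi^{\rm w}_{s,p}(0\leftrightarrow\partial\Lambda_s)$. By monotonicity and (H), for every subgraph $G$,
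$$\psi_U\big(\Lambda_s(x)\leftrightarrow T\setminus\Lambda_{2s-1}(x)\big)\le1-\kappa\qquad\text{if }4s<n\text{ and }U\supset\Lambda_{2s-1}(x),$$
$$\psi_U\big(x\leftrightarrow T\setminus\Lambda_{s-1}(x)\big)\le\alpha(s)\qquad\text{if }2s<n\text{ and }U\supset\Lambda_{s-1}(x).$$

## 3. Two percolation estimates

An *$s$-net* of a set is a maximal subset whose pairwise distances exceed $s$. The boxes of radius $s$ centred at its points cover the set.

**Lemma 3.** *Let $4\le r<n$, let $Y$ lie in a box of radius $Mr$, and let $U\supset Y^r\setminus Y$. There is $\theta=\theta(d,\kappa,M)>0$ such that, for every subgraph $G$,*
$$\psi_U(Y\leftrightarrow T\setminus Y^r)\le\min\big\{1-\theta,\ |Y^r|\,\alpha(\lfloor r/2\rfloor)\big\}.$$

*Proof.* Let $s=\lfloor r/4\rfloor\ge r/8$, and let $\mathcal X$ be an $s$-net of $\{y:\rho(y,Y)=2s\}$. Then $|\mathcal X|\le C(d,M)$, and $\Lambda_{2s-1}(x)\subset Y^r\setminus Y$ for every $x\in\mathcal X$.

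A path from $Y$ to $T\setminus Y^r$ visits some $\Lambda_s(x)$ with $x\in\mathcal X$, and it is not contained in $\Lambda_{2s-1}(x)$. By (F3) and FKG, the probability that none of these annuli is crossed is at least $\kappa^{|\mathcal X|}$. This gives the first bound.

For the second bound take $s=\lfloor r/2\rfloor$. The path visits a vertex $y$ with $\rho(y,Y)=s$, and it is not contained in $\Lambda_{s-1}(y)\subset Y^r\setminus Y$. Apply (F3) and a union bound over $y$. ∎

**Lemma 4.** *Let $4\le r<n$, let $W$ lie in a box of radius $Mr$, and suppose $\rho(A,W)>2r$. Consider the clusters formed by the open edges that meet neither $A$ nor $W$. Let $N$ be the number of these clusters that intersect both $A^1$ and $W^1$. Then, for **every** $\lambda>0$,*
$$\mathbb E[e^{\lambda N}\mid\mathcal F_{W^{2r}}]\le C(d,\kappa,M,\lambda).$$

*Proof.* **One annulus.** Let $1\le s<n/4$ and $B_x=\Lambda_{2s-1}(x)$. Among the clusters formed by the open edges meeting $B_x$, let $N_x$ count those that intersect both $\Lambda_s(x)$ and $T\setminus B_x$.

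Condition on $\mathcal F_{B_x}$. Reveal these clusters for the vertices of $\Lambda_s(x)$, one at a time, and stop when $j$ crossing clusters have been found. Let $I$ be the union of the revealed clusters. The revealed edges are those of $[B_x]$ that meet $I$, and the open ones have both endpoints in $I$.

Hence $\psi_{B_x}$, conditioned on the revealed states, is the measure $\psi_{B_x}$ of the graph with the revealed edges deleted. A further crossing cluster uses only unrevealed edges. By (F2) and (F3), it exists with conditional probability at most $1-\kappa$. Thus $\mathbb P(N_x\ge j\mid\mathcal F_{B_x})\le(1-\kappa)^j$, and there is $t=t(\kappa)>0$ such that
$$\mathbb E[e^{tN_x}\mid\mathcal F_{B_x}]\le2.\tag{2}$$

**Many annuli.** Put $\chi=9^d$ and $m=\lceil\lambda\chi/t\rceil$. If $r<4m$, then $N\le|W^1|\le C(d,M,m)$ and we are done. Otherwise let $s=\lfloor r/(4m)\rfloor\ge r/(8m)$.

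For $1\le j\le m$, let $\mathcal X_j$ be an $s$-net of $\{y:\rho(y,W)=6js\}$, and put $\mathcal X=\bigcup_j\mathcal X_j$. The points of $\mathcal X$ are more than $s$ apart, so $|\mathcal X|\le C(d,M,m)$. For $x\in\mathcal X$, the box $\Lambda_{2s}(x)$ lies in $W^{2r}\setminus W$, and therefore avoids $A\cup W$.

A cluster counted by $N$ runs from distance at most $1$ from $W$ to distance at least $2r$. So for each $j$ it contains a cluster counted by $N_x$ for some $x\in\mathcal X_j$. Distinct clusters counted by $N$ contain distinct such clusters. Therefore
$$mN\le\sum_{x\in\mathcal X}N_x .$$

Each point of $\mathcal X$ has fewer than $\chi$ other points of $\mathcal X$ within distance $4s$. We can thus partition $\mathcal X$ into $\chi$ classes, within each of which the boxes $\Lambda_{2s}(x)$ are disjoint. Applying (2) successively to the points of a class $\mathcal Y$ gives
$$\mathbb E\Big[\exp\Big(t\sum_{x\in\mathcal Y}N_x\Big)\,\Big|\,\mathcal F_{W^{2r}}\Big]\le2^{|\mathcal X|}.$$
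Since $\lambda N\le(t/\chi)\sum_{x\in\mathcal X}N_x$, Hölder's inequality over the classes yields $\mathbb E[e^{\lambda N}\mid\mathcal F_{W^{2r}}]\le2^{|\mathcal X|}$. ∎

## 4. Splitting a conditional variance

We start with a standard two-block estimate.

**Lemma 5.** *Let $\xi,\zeta$ be random variables on a finite probability space with measure $\pi$. Suppose that $\pi(\zeta\in\cdot\mid\xi)\ge\theta\nu(\cdot)$ for some $\theta>0$ and a fixed probability measure $\nu$. Then*
$$\operatorname{Var}_\pi f\le\frac{\pi[\operatorname{Var}(f\mid\xi)]+\pi[\operatorname{Var}(f\mid\zeta)]}{1-\sqrt{1-\theta}} .$$

*Proof.* Write $\pi(\zeta\in\cdot\mid\xi)=\theta\nu+(1-\theta)\nu_\xi$, where $\nu_\xi$ is a probability measure. For $g=g(\zeta)$ of mean zero,
$$\operatorname{Var}_\pi(\pi[g\mid\xi])\le(1-\theta)^2\,\pi[\nu_\xi(g^2)]\le(1-\theta)\,\pi[g^2].$$
Hence a function of $\xi$ and a function of $\zeta$ have correlation at most $\varrho=\sqrt{1-\theta}$.

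Assume $\pi[f]=0$. Set $f_1=\pi[f\mid\xi]$, $f_2=\pi[f\mid\zeta]$ and $\Sigma=\|f_1\|^2+\|f_2\|^2$. Then
$$\Sigma=\langle f,f_1+f_2\rangle\le\|f\|\sqrt{(1+\varrho)\Sigma},$$
so $\Sigma\le(1+\varrho)\|f\|^2$. The numerator in the statement equals $2\|f\|^2-\Sigma$, which is at least $(1-\varrho)\|f\|^2$. ∎

For the rest of this section, let $A=A_1\cup A_2\subset T$ and $4\le r<n$. Define
$$R=A^{3r},\qquad X=A_2^{3r},\qquad Z=A_2^{5r}\setminus R,\qquad W=Z^r .$$
Thus $Z$ is the part of the exterior of $R$ that lies near $A_2$. Directly from the definitions,
$$R\setminus X\subset A_1^{3r},\qquad X^{r+1}\subset R\cup Z,\qquad\rho(A,W)>2r,\qquad W^{2r}\subset A_2^{8r}.\tag{3}$$
The auxiliary constraint is
$$\mathcal G=\{Z\not\leftrightarrow T\setminus W\}.$$
It depends only on the edges in $[W]$, so $\mathcal G\in\mathcal F_A$.

### 4.1 Splitting under the constraint

**Lemma 6.** *Let $\theta>0$ be such that $\psi_U(X\leftrightarrow T\setminus X^r)\le1-\theta$ for every subgraph of $G$ and every $U\supset X^r\setminus X$. Then*
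$$\mathbb E[\mathbf 1_{\mathcal G}\operatorname{Var}_Af]\le\frac{D(A_1^{8r})+D(A_2^{8r})}{1-\sqrt{1-\theta}} .$$

*Proof.* **Step 1: expose a free boundary.** Let $\mathcal C$ be the union of the open clusters that intersect $Z$, so that $\mathcal G=\{\mathcal C\subset W\}$. Let $\mathcal H$ be the $\sigma$-algebra generated by the set $\mathcal C$, the variables in $[\mathcal C]$, and the variables outside $[R]$.

The event $\{\mathcal C=I\}$ is determined by the variables in $[I]$. So an atom of $\mathcal H$ on which $\mathcal C=I$ is a cylinder. It fixes the variables in $[I]$ and those outside $[R]$, and imposes no other condition.

If $I\subset W$, none of these variables is in $[A]$. Hence $\mathbf 1_{\mathcal G}\mathbb E[f\mid\mathcal H]$ is $\mathcal F_A$-measurable, and (1) gives
$$\mathbb E[\mathbf 1_{\mathcal G}\operatorname{Var}_Af]\le\mathbb E[\operatorname{Var}(f\mid\mathcal H)].\tag{4}$$

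**Step 2: a minorization on each atom.** Fix an atom with $\mathcal C=I$, and let $\pi$ be the conditional law on it. Let $G'$ be $G$ with all edges meeting $I$ deleted. By (F1), the unfixed variables follow the model on $G'$, conditioned on the variables outside $[R]$. The spins in $I$ are fixed and play no role.

Let $\xi$ be the collection of variables outside $[R\setminus X]$, and let $\zeta$ be the collection of variables outside $[X^r]$. We claim that they satisfy the hypothesis of Lemma 5.

Let $\psi$ be the measure $\psi_{R\setminus X}$ of the graph $G'$. Since the vertices of $I$ are isolated in $G'$, it equals $\psi_{(R\setminus X)\cup I}$. By (3) and $Z\subset I$, the set $(R\setminus X)\cup I$ contains $X^r\setminus X$. So $\psi(X\leftrightarrow T\setminus X^r)\le1-\theta$.

Fix a value of $\xi$. We couple the edge configuration $\omega$ of a sample from $\pi(\cdot\mid\xi)$ with $\bar\omega\sim\psi$, as follows. Start with $Q=X$. While some unexamined edge $e$ of $G'$ meets both $Q$ and $R\setminus X$, take the first such edge in a fixed order. Sample $\omega_e$ and $\bar\omega_e$ from their respective conditional laws given the examined edges, using one common uniform variable. If $\bar\omega_e=1$, add the endpoints of $e$ to $Q$.

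By (F2) and induction, $\omega_e\le\bar\omega_e$ on every examined edge. The final set $Q$ consists of $X$ and the vertices joined to $X$ in $\bar\omega$. Its law does not depend on $\xi$, and $Q\subset X^r$ with probability at least $\theta$.

Suppose that $Q\subset X^r$. An edge of $G'$ from $Q$ to $T\setminus Q$ has its outer endpoint in $X^{r+1}\setminus(X\cup I)$, which is contained in $R\setminus X$ by (3). This edge was therefore examined. It is closed in $\bar\omega$, and hence in $\omega$.

All examined edges belong to $[Q]$. All variables that are fixed by $\xi$ but not by the atom belong to $[X]\subset[Q]$. By (F1), the conditional law of the variables outside $[Q]$ thus depends only on $Q$ and on the atom. These variables include $\zeta$. Writing $\nu_Q$ for the resulting law of $\zeta$, we obtain
$$\pi(\zeta\in\cdot\mid\xi)\ \ge\sum_{Q_0\subset X^r}\psi(Q=Q_0)\,\nu_{Q_0}(\cdot).$$
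The right side does not depend on $\xi$ and has mass at least $\theta$. This proves the claim.

**Step 3: average.** Apply Lemma 5 on each atom and average over the atoms. Extra conditioning lowers the expected conditional variance, so
$$(1-\sqrt{1-\theta})\,\mathbb E[\operatorname{Var}(f\mid\mathcal H)]\le D(R\setminus X)+D(X^r).$$
The lemma follows from (3), (4) and the monotonicity of $D$. ∎

### 4.2 Removing the constraint

The next lemma converts a rare event into a small multiple of a variance on a larger set.

**Lemma 7.** *Let $A,B'\subset B\subset T$. If $\mathcal B\in\mathcal F_A$ and $\mathbb P(\mathcal B\mid\mathcal F_{B'})\le\varepsilon$, then*
$$\mathbb E[\mathbf 1_{\mathcal B}\operatorname{Var}_Af]\le2D(B')+2\varepsilon D(B).$$

*Proof.* By (1), the left side is at most
$$\mathbb E[\mathbf 1_{\mathcal B}(f-\mathbb E_Bf)^2]\le2\,\mathbb E[(f-\mathbb E_{B'}f)^2]+2\,\mathbb E[\mathbf 1_{\mathcal B}(\mathbb E_{B'}f-\mathbb E_Bf)^2].$$
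The first term is $2D(B')$. The function $\mathbb E_{B'}f-\mathbb E_Bf$ is $\mathcal F_{B'}$-measurable, and its squared norm is $D(B)-D(B')\le D(B)$. Conditioning on $\mathcal F_{B'}$ bounds the second term by $2\varepsilon D(B)$. ∎

**Proposition 8.** *Given $M,\gamma\ge1$, there are arbitrarily large constants $\Gamma$, depending only on $d,q,\kappa,M,\gamma$, with the following property. If $4\le r<n$, $A=A_1\cup A_2$, and $A_2$ lies in a box of radius $Mr$, then*
$$D(A)\le\Gamma\big[D(A_1^{8r})+D(A_2^{8r})\big]+\Gamma^{-\gamma}D(A^{8r}).\tag{5}$$

*Proof.* Let $\theta=\theta(d,\kappa,M+5)$ be given by Lemma 3. It is admissible in Lemma 6. By (F2), and Lemma 3 with $Y=Z$ and $U=W$, we also have $\mathbb P(\mathcal G\mid\mathcal F_W)\ge\theta$. Let $N$ be as in Lemma 4. It is $\mathcal F_{A\cup W}$-measurable.

**Step 1: comparison with a product.** Condition on $\mathcal F_{A\cup W}$. Let $\pi$ be the conditional law of the pair $(u,w)$ of configurations in the disjoint blocks $[A]$ and $[W]$. We claim that there is a product law $\tilde\pi$ for $(u,w)$ with
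$$q^{-N}\tilde\pi\le\pi\le q^N\tilde\pi.\tag{6}$$

In the Potts case $\pi$ is itself a product, because no edge meets both $A$ and $W$.

In the FK case, contract all fixed open edges. For an edge set in the contracted graph, let $\operatorname{rk}$ be the size of a spanning forest. The number of clusters is a constant minus $\operatorname{rk}(u\cup w)$.

At most $N$ vertices of the contracted graph are incident both to an edge of $[A]$ and to an edge of $[W]$. Splitting each of them in two makes $u$ and $w$ vertex-disjoint. Undoing one split lowers the rank by at most one. Hence
$$\Delta(u,w):=\operatorname{rk}(u)+\operatorname{rk}(w)-\operatorname{rk}(u\cup w)\in[0,N].$$
The weight of $(u,w)$ is a function of $u$, times a function of $w$, times $q^{\Delta(u,w)}$. This proves (6). In particular $\tilde\pi(\mathcal G)\ge q^{-N}\theta$.

**Step 2: small $N$.** Let $(u,w)$ and $(u',w')$ be independent samples from $\tilde\pi$. Then
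$$\begin{aligned}(f(u,w)-f(u',w))^2\le{}&3(f(u,w)-f(u,w'))^2+3(f(u,w')-f(u',w'))^2\\&+3(f(u',w')-f(u',w))^2 .\end{aligned}$$
Multiply by $\mathbf 1_{\mathcal G}(w')$ and take expectations. With variances computed under $\tilde\pi$, this gives
$$\tilde\pi(\mathcal G)\,\tilde\pi[\operatorname{Var}(f\mid w)]\le3\,\tilde\pi[\mathbf 1_{\mathcal G}\operatorname{Var}(f\mid w)]+6\,\tilde\pi[\operatorname{Var}(f\mid u)].$$
Each of the three expected variances is a minimum as in (1). By (6), each changes by a factor of at most $q^N$ when $\tilde\pi$ is replaced by $\pi$. Thus
$$\pi[\operatorname{Var}_Af]\le6\theta^{-1}q^{3N}\,\pi[\mathbf 1_{\mathcal G}\operatorname{Var}_Af+\operatorname{Var}_Wf].$$
Fix $K\ge0$ and average this over the event $\{N\le K\}$. By Lemma 6, the inequality $1-\sqrt{1-\theta}\ge\theta/2$, and $W\subset A_2^{8r}$,
$$\mathbb E[\mathbf 1_{\{N\le K\}}\operatorname{Var}_Af]\le18\,\theta^{-2}q^{3K}\big[D(A_1^{8r})+D(A_2^{8r})\big].\tag{7}$$

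**Step 3: large $N$.** Apply Lemma 7 with $\mathcal B=\{N>K\}$, $B'=W^{2r}$ and $B=A^{8r}$. By Lemma 4, with $M+6$ in place of $M$, for every $\lambda>0$,
$$\mathbb E[\mathbf 1_{\{N>K\}}\operatorname{Var}_Af]\le2D(A_2^{8r})+C(d,\kappa,M,\lambda)\,e^{-\lambda K}D(A^{8r}).\tag{8}$$
Choose $\lambda=3\gamma\log(2q)+1$ and $\Gamma=20\,\theta^{-2}(2q)^{3K}$. For all large $K$, the last coefficient in (8) is at most $\Gamma^{-\gamma}$. Adding (7) and (8) proves (5). ∎

## 5. The recursion over scales

For integers $\ell\ge1$, define
$$S(\ell)=\sum_{x\in T}D(\Lambda_\ell(x)).$$
The function $S$ is increasing, and $S(\ell)=n^d\operatorname{Var}f$ for $\ell\ge n$.

**Proposition 9.** *There are constants $C,z_0>0$ such that $S(\ell)\le C\ell^{z_0}\mathcal E(f)$ for all $\ell\ge1$. In particular, $t_{\rm rel}\le Cn^{z_0}$.*

*Proof.* Put $J=4^d$ and $\ell_0=64J$. Take $\Gamma\ge4J^2$ from Proposition 8, with $M=16J$ and $\gamma=2J$. Set $a=J\Gamma^J$.

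**A three-scale inequality.** Let $\ell$ be a power of two with $\ell_0\le\ell<n$, and let $r=\ell/(16J)\ge4$. The box $\Lambda_{2\ell}(x)$ is the union of the $J$ boxes $B_i=\Lambda_{\ell/2}(x+y_i)$, where $y_i$ ranges over $\{\pm\ell/2,\pm3\ell/2\}^d$. We remove these boxes one at a time. Put
$$H_i=(B_{i+1}\cup\dots\cup B_J)^{8ri},\qquad 0\le i\le J,$$
so that $H_0=\Lambda_{2\ell}(x)$ and $H_J=\emptyset$.

Apply (5) to $A=H_{i-1}$, with
$$A_1=(B_{i+1}\cup\dots\cup B_J)^{8r(i-1)},\qquad A_2=B_i^{8r(i-1)}.$$
Since $8rJ=\ell/2$, we get
$$D(H_{i-1})\le\Gamma D(H_i)+\Gamma D(\Lambda_\ell(x+y_i))+\Gamma^{-2J}D(\Lambda_{4\ell}(x)).$$
Iterating over $i=1,\dots,J$ gives
$$D(\Lambda_{2\ell}(x))\le\Gamma^J\sum_{i=1}^JD(\Lambda_\ell(x+y_i))+J\Gamma^{-J-1}D(\Lambda_{4\ell}(x)).$$
Note that $J\Gamma^{-J-1}=J^2/(a\Gamma)\le1/(4a)$. Summing over $x$, we obtain
$$S(2\ell)\le a\,S(\ell)+\frac1{4a}\,S(4\ell).\tag{9}$$

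**Absorption.** We claim that
$$S(2\ell)\le2a\,S(\ell)\qquad\text{for every power of two }\ell\ge\ell_0.\tag{10}$$
For $\ell\ge n$ this holds because $S(2\ell)=S(\ell)$. Now let $\ell<n$, and suppose that (10) holds for $2\ell$. Then the last term in (9) is at most $S(2\ell)/2$, and (10) follows for $\ell$. Downward induction proves the claim.

**The smallest scale.** Let $A=\Lambda_{\ell_0}(x)$ and condition on $\mathcal F_A$.

In the FK case, the law of $[A]$ has density between $q^{-2d|A|}$ and $q^{2d|A|}$ with respect to the Bernoulli$(p)$ product measure. In the Potts case, summing out the edges of $[A]$ shows that $\sigma_A$ has the Potts law given the spins outside $A$. Its density with respect to the uniform measure lies between $e^{-2d\beta|A|}$ and $e^{2d\beta|A|}$, and $\beta\le-\log(1-p_0)$.

In both cases, apply the Efron–Stein inequality to the product measure and transfer it using (1). This bounds $D(A)$ by a constant times the sum of those terms of $\mathcal E(f)$ whose coordinate lies in $[A]$. Summing over $x$ gives $S(\ell_0)\le C\mathcal E(f)$.

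Together with (10) and the monotonicity of $S$, this proves the proposition with $z_0=\log_2(2a)$. ∎

Proposition 9 suffices for parts (a) and (b) of Theorem 1. The next section is needed only for the bound in terms of $p_0-p$.

## 6. The near-critical bound

Let $\delta=p_0-p>0$.

**Lemma 10.** *There is $\eta>0$ such that $\alpha(s)\le C\exp(-c\,\delta s^\eta)$ for all $s\ge1$.*

*Proof.* We follow [DRT19]. The event $\{\Lambda_{2^i}\leftrightarrow\partial\Lambda_{2^{i+1}}\}$ depends only on edges that meet $\Lambda_{2^{i+1}-1}$ and do not meet $\Lambda_{2^i-1}$. Given the edges that do not meet $\Lambda_{2^{i+1}-1}$, it has probability at most $1-\kappa$. Hence, uniformly in $p\le p_0$,
$$\alpha(s)\le(1-\kappa)^{\lfloor\log_2s\rfloor}\le Cs^{-\eta}\tag{11}$$
for some $\eta\in(0,1/2]$.

Let $\mu=\phi^{\rm w}_{s,p}$ and $j=\lfloor s/2\rfloor$. Let $\mathcal A_i(x)$ be the event that $x$ is joined to a vertex at graph distance $i$ from it, and put $\mathcal A=\mathcal A_j(0)$. Lemma 3.2 of [DRT19], valid for every monotonic measure, states that
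$$\sum_e\operatorname{Cov}_\mu(\mathbf 1_{\mathcal A},\omega_e)\ \ge\ \frac{j\,\mu(\mathcal A)(1-\mu(\mathcal A))}{4\max_{|x|_1\le j}\sum_{i=0}^{j-1}\mu(\mathcal A_i(x))}.$$
By (11) and monotonicity, $\mu(\mathcal A_i(x))\le C(i+1)^{-\eta}$ whenever $i\le j$ and $|x|_1\le j$. So the denominator is at most $Cj^{1-\eta}$, and $\mu(\mathcal A)\le1/2$ for large $s$.

The left side equals $p(1-p)\frac{d}{dp}\mu(\mathcal A)$. For large $s$ we therefore have $\frac d{dp}\log\mu(\mathcal A)\ge cs^\eta$ on $(0,p_0]$. Integrate from $p$ to $p_0$ and use $\alpha(s)\le\mu(\mathcal A)$. Bounded values of $s$ are covered by enlarging $C$. ∎

*Proof of Theorem 2.* By Proposition 9, it remains to prove $t_{\rm rel}\le C\delta^{-C}$.

Put $\tau=1/(2z_0+2)$ and $L_0=C_0\delta^{-2/(\tau\eta)}$, where $C_0$ is a large constant. If $n<L_0$, Proposition 9 already gives the bound. For an integer $L$ with $L_0\le L\le n$, set
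$$r=\lceil L^\tau\rceil,\qquad s=\lfloor r/2\rfloor,\qquad\varepsilon=(13L)^d\alpha(s),\qquad L'=\lceil L/2\rceil+2^{d+3}r .$$
We have $\delta s^\eta\ge cL^{\tau\eta/2}$. By Lemma 10, we can choose $C_0$ so that
$$4\le r<L,\qquad L'\le3L/4,\qquad\sqrt\varepsilon\le\tfrac12L^{-z_0}.$$

Let $A=A_1\cup A_2$, where $A_2$ is a box of radius at most $L$, and use the notation of Section 4. Both $X^r$ and $Z$ have at most $(13L)^d$ points. By the second bound in Lemma 3, Lemma 6 applies with $\theta=1-\varepsilon$. Since $(1-\sqrt\varepsilon)^{-1}\le1+2\sqrt\varepsilon$,
$$\mathbb E[\mathbf 1_{\mathcal G}\operatorname{Var}_Af]\le D(A_1^{8r})+D(A_2^{8r})+4\sqrt\varepsilon\,D(A^{8r}).$$

If $\mathcal G$ fails, then $y\leftrightarrow T\setminus\Lambda_{s-1}(y)$ for some $y\in Z$. Each of these events lies in $\mathcal F_A$. By (F2) and (F3), each has probability at most $\alpha(s)$ given $\mathcal F_{\Lambda_r(y)}$. Apply Lemma 7 to each of them, with $B'=\Lambda_r(y)$ and $B=A^{8r}$. Since $2|Z|\alpha(s)\le2\varepsilon\le\sqrt\varepsilon$, we get
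$$D(A)\le D(A_1^{8r})+D(A_2^{8r})+2\sum_{y\in Z}D(\Lambda_r(y))+5\sqrt\varepsilon\,D(A^{8r}).\tag{12}$$
Moreover $Z\subset A_2^{5r}\setminus A_2^{3r}$, so $|Z|\le CrL^{d-1}$.

Cover $\Lambda_L(x)$ by the $2^d$ boxes of radius $\lceil L/2\rceil$ centred at the points of $x+\{\pm\lceil L/2\rceil\}^d$. Remove them one at a time as in Section 5, using (12) in place of (5). All sets that occur are translates by $x$ of fixed sets. Summing over $x$ therefore gives
$$S(L)\le2^dS(L')+CrL^{d-1}S(r)+C\sqrt\varepsilon\,S(2L).$$
By Proposition 9 and $r^{1+z_0}\le CL^{1/2}$, the last two terms total at most $CL^{d-1/2}\mathcal E(f)$. Also $2L'/L\le1+CL^{-1/2}$. Hence $v(L)=L^{-d}S(L)$ satisfies
$$v(L)\le(1+CL^{-1/2})\,v(L')+CL^{-1/2}\mathcal E(f).$$

Iterate this from $L=n$ until the first scale $L_*<L_0$. The scales decrease geometrically, so the sum of $L^{-1/2}$ over them is bounded. Using Proposition 9 once more,
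$$\operatorname{Var}f=v(n)\le C\big(v(L_*)+\mathcal E(f)\big)\le CL_0^{z_0}\,\mathcal E(f).\qquad∎$$

*Remark.* By the exponential decay proved in [DRT19], (H) holds at every $p_0<p_c$ in every dimension. Theorem 2 therefore also gives a bounded relaxation time for the Potts dynamics on tori throughout the high-temperature phase. That regime was recently treated in [BGPZ26] and [YK26], and we claim no novelty for it.

## 7. Proof of Theorem 1

**Hypothesis (H).** Let $d=2$, $q\in[1,4]$ and $p_0=p_c$. We use the box-crossing theorem of Duminil-Copin, Sidoravicius and Tassion [DST17], who establish the equivalent properties of their Theorem 3 for $1\le q\le4$. It states that a rectangle of fixed aspect ratio is crossed with probability bounded below, uniformly in its size and in boundary conditions placed at a distance proportional to its size.

By self-duality, the same holds for dual crossings. By FKG, a bounded number of dual crossings combine into a dual circuit in $\Lambda_{3s/2}\setminus\Lambda_s$ surrounding $\Lambda_s$, with $\phi^{\rm w}_{2s,p_c}$-probability bounded below for all large $s$. Such a circuit prevents $\Lambda_s\leftrightarrow\partial\Lambda_{2s}$. For each of the finitely many remaining $s$, the probability in (H) is less than one. So (H) holds with some $\kappa=\kappa(q)>0$.

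**Periodic and free boundary conditions.** A subgraph of the $n\times n$ box is a subgraph of the torus of side $n$. Theorem 2 gives $t_{\rm rel}\le Cn^z$ for both dynamics. At $p_c$ we have $\log(4/\pi_{\min})\le Cn^2$, so $t_{\rm mix}\le Cn^{z+2}$. This proves (b), and (a) apart from the wired case.

**Wired boundary conditions.** After the boundary is identified, edges between boundary vertices become loops. They evolve independently of everything else, with relaxation time one. The rest of the graph is the planar dual of a smaller box with free boundary conditions. At $p_c$, the map $\omega\mapsto\omega^*$ carries one FK measure to the other [G06, Section 6.1]. It acts edge by edge, so it also carries one Glauber dynamics to the other. This completes (a).

**Part (c).** For $p\le p_c$ this is Theorem 2. For $p>p_c$, define $p^*$ by $pp^*=q(1-p)(1-p^*)$. The map $p\mapsto p^*$ fixes $p_c$ and has derivative at most $-1/q$, so $p_c-p^*\ge(p-p_c)/q$.

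The torus is isomorphic to its dual. Euler's formula gives
$$k(\omega^*)=k(\omega)+|\omega|-n^2+1-h(\omega),$$
where $h(\omega)\in\{0,1,2\}$ is the rank of the subgroup of the homology of the torus generated by the cycles of $\omega$. Thus, if $\omega$ has the FK law at $p$, then $\omega^*$ has density between $q^{-2}$ and $q^2$ with respect to the FK law at $p^*$. By (1), the two relaxation times differ by a factor of at most $q^4$. The bound at $p$ follows from the bound at $p^*$. ∎
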